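\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,parskip,hyperref}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}[mydef]{Remark}
\newtheorem{conj}[mydef]{Conjecture}
\theoremstyle{plain}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathbf{M}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}
\title{The exponential type conjecture for the big quantum cohomology\\ of projective varieties}
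\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the big quantum $t$-connection of any smooth complex projective variety has unramified exponential type and quasi-unipotent regularized monodromies, at every point of its non-archimedean parameter space. We also bound the Jordan type of these monodromies by that of quantum multiplication with the Euler field. There is no assumption on the first Chern class. In place of quantum Steenrod operations the proof uses the integrality of quantum $K$-theory, and in place of Katz's local monodromy theorem it uses a $p$-adic estimate for $q$-difference operators at a $p$-th root of unity.
\end{abstract}

\section{Introduction}
Let $X$ be a connected smooth complex projective variety of dimension $n$. Put $H=H^{\mathrm{ev}}(X;\Q)$ and choose a basis $\phi_1,\dots,\phi_r$ with $\phi_j\in H^{2d_j}(X;\Q)$. Let $\K$ be an algebraically closed field of characteristic zero, complete for a nontrivial non-archimedean absolute value which is trivial on $\Q$. The complex Novikov field, with formal parameter $\mathsf{s}$, is an example. A \emph{point} $b=(Q,\tau)$ of the parameter space of $X$ consists of
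\begin{itemize}
\item a homomorphism $\beta\mapsto Q^\beta\in\K^\times$ on the group of numerical classes of curves, such that $-\log|Q^\beta|=\omega\cdot\beta$ for some ample real class $\omega$;
\item a class $\tau=\sum_j\tau_j\phi_j\in H\otimes\K$ with all $|\tau_j|<1$.
\end{itemize}
The big quantum product $\star_\tau$ on $H^*(X;\K)$ converges at every point.

\begin{mydef}
The \emph{big quantum $t$-connection} at $b$ is the connection
\begin{equation}\label{eq:conn}
\nabla^b_{\partial_t}=\partial_t+\frac{\mu}{t}-\frac{E\star_\tau}{t^2},\qquad E=c_1(X)+\sum_j(1-d_j)\tau_j\phi_j,
\end{equation}
on $H^*(X;\K)((t))$. Here $\mu$ acts on $H^k(X)$ by $\frac{k-n}{2}$.
\end{mydef}

By the Hukuhara--Levelt--Turrittin theorem, formal solutions of a connection with a double pole are built from powers of $t$, logarithms, and exponentials of polynomials in some root of $t^{-1}$. For a general connection, factors such as $\exp(t^{-1/2})$ do occur, and the powers of $t$ are arbitrary. The following prediction goes back to \cite[Conjecture 3.4]{KKP} and \cite[Section 2.5]{GGI}. We state it for the family \eqref{eq:conn}.

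\begin{conj}[The exponential type conjecture]\label{conj}
The connection $\nabla^b$ has \emph{unramified exponential type}: over $\K((t))$ it is isomorphic to
\begin{equation}\label{eq:exptype}
\bigoplus_{\lambda}\Big(\K((t))^{r_\lambda},\ \partial_t-\frac{\lambda}{t^2}-\frac{C_\lambda}{t}\Big),
\end{equation}
where $\lambda$ runs over the eigenvalues of $E\star_\tau$, with multiplicities $r_\lambda$, and the $C_\lambda$ are constant matrices. Moreover, the eigenvalues of the $C_\lambda$ are rational, that is, the \emph{regularized monodromies} are quasi-unipotent.
\end{conj}

Chen \cite{Ch1} proved this for the small quantum connection ($\tau=0$) of a closed monotone symplectic manifold. Among projective varieties, his theorem concerns Fano manifolds along the anticanonical line in the parameter space. We remove both restrictions.

\begin{thm}\label{main}
Conjecture \ref{conj} holds for every smooth complex projective variety $X$ and every point $b$. Furthermore, the nilpotent part of $C_\lambda$ lies in the closure of the conjugacy class of $E\star_\tau-\lambda$, acting on the generalized $\lambda$-eigenspace.
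\end{thm}

\begin{rmk}
\begin{enumerate}[label=\roman*)]
\item Three kinds of points deserve mention. Taking the coordinates of $b$ to be powers of $\mathsf s$ with rationally independent exponents gives the generic point of big quantum cohomology. Taking $\tau=0$ and $Q^\beta=\mathsf s^{\omega\cdot\beta}$ gives the small quantum connection for any K\"ahler class $\omega$. If $X$ is Fano, we may take $\tau=0$ and $Q^\beta=a^\beta\mathsf s^{c_1\cdot\beta}$ for a complex character $a$. By homogeneity this gives the small quantum connection over $\CC$ at every value $a$ of the Novikov variables.
\item The first general result was obtained by Pomerleano--Seidel \cite{PS1}, for monotone manifolds with a suitable smooth anticanonical divisor. Chen \cite{Ch1} removed the divisor by combining quantum Steenrod operations with Katz's theorem \cite{Ka}. Pomerleano--Seidel \cite{PS2} then refined his method to prove the bound on the nilpotent part, again for the small connection of a monotone manifold. The last sentence of Theorem \ref{main} extends their bound. A categorical counterpart is studied in \cite{Ch2}.
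\item The summands of \eqref{eq:conn} underlie the theory of atoms \cite{KKPY}. In that context, exponential type has been available for varieties with nef canonical class and, through Chen's theorem, on the anticanonical line of a Fano variety; see \cite[Section 3.2]{CCKKM}. Theorem \ref{main} gives every such summand a quasi-unipotent formal monodromy.
\item Our geometric input, Theorem \ref{adelic}, comes from algebraic geometry. We therefore prove nothing new about non-algebraic symplectic manifolds. Nor do we extend the bound on Jordan blocks in terms of $n$ obtained in \cite{PS1}.
\end{enumerate}
\end{rmk}

There is a basic obstacle to running Chen's argument on \eqref{eq:conn}. The structure constants have denominators, coming from automorphisms of stable maps and from the divided powers of $\tau$, so the connection cannot in general be reduced mod $p$. Any fixed truncation can be reduced for large $p$. However, a term of order $d$ in the formal normal form shows up in the $p$-curvature only at order $pd$, where denominators divisible by $p$ are already present. Two tools get around this.

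\textbf{$q$-curvature}. Exponentiating the quantum connection along the Euler field gives a $q$-difference operator $A\sigma$. Here $q=e^t$, $A$ is a matrix, and $\sigma$ rescales the coordinates by powers of $q$. If $q$ can be specialized to a primitive $p$-th root of unity, then $\sigma^p=1$ and $(A\sigma)^p$ is a matrix, the \emph{$q$-curvature}. For quiver varieties, Koroteev--Smirnov \cite{KS} related its spectrum to the Frobenius twist of quantum multiplication, and degenerated it $p$-adically to the $p$-curvature; see also \cite{EV}. Bai--Lee \cite{BL} identified it with a quantum Adams operation in quasimap $K$-theory. Part 2) of Proposition \ref{model} is a statement of the same kind.

\textbf{Quantum $K$-theory}. $K$-theoretic Gromov--Witten invariants \cite{Lee} are integers for every $X$, and their permutation-equivariant generating series involve no divided powers. The \emph{adelic characterization} of Givental--Tonita \cite{GT} and Givental \cite{Gi} describes the poles of these series at all roots of unity in terms of big quantum cohomology. They used it to construct $q$-difference module structures in quantum $K$-theory. We use it to transfer integrality to quantum cohomology.

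The argument has the following steps.
\begin{enumerate}[label=\arabic*)]
\item Quantum $K$-theory provides an integral structure on big quantum cohomology. It is centered at a class $\chi\in H^{\geq4}$ which is usually not fixed by the Euler field. For large $p$, we move the center to $\tau=0$ by a $p$-adic Birkhoff factorization (Proposition \ref{frame}).
\item It follows that, to any prescribed order, the exponentiated quantum connection agrees with a $p$-integral $q$-difference operator whose $q$-curvature is known up to conjugacy (Proposition \ref{model}).
\item We reduce Theorem \ref{main} to the case where $b$ is a formal arc over a number field (Appendix \ref{app}).
\item We compute the $q$-curvature a second time, from the formal normal form of $\nabla^b$, after giving the parameter of the arc a $p$-adic value which is small but much larger than $q-1$. Comparing the two answers proves the theorem (Section \ref{sec:proof}). The last part of the comparison is modelled on \cite{Ka} and \cite{PS2}.
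\end{enumerate}

\section{Formal connections and $q$-difference operators}\label{sec:formal}
This section contains the algebraic preliminaries. Until Appendix \ref{app}, we only consider even cohomology.

\textbf{Normal forms}. Let $F$ be a field of characteristic zero and let $U,\mu\in\Mat_r(F)$. For an eigenvalue $\lambda$ of $U$, write $r_\lambda$ for its multiplicity and $\rho_{\lambda,j}$ for the rank of $(U-\lambda)^j$ on its generalized eigenspace.

\begin{lemma}\label{HLT}
After a finite extension of $F$, there are an integer $h\geq1$ and a matrix $G\in\GL_r(F((v^{1/h})))$, with Laurent polynomial entries, such that
\begin{equation}\label{eq:HLT}
G^{-1}\circ\Big(v\partial_v+\mu-\frac Uv\Big)\circ G=v\partial_v-\bigoplus_\lambda\Big(\frac{\lambda}{v}+B_\lambda(v)\Big)-B'(v),\qquad B_\lambda(v)=C_\lambda+\sum_{0<\alpha<1}B_{\lambda,\alpha}v^{-\alpha}.
\end{equation}
Here the block labeled by $\lambda$ has size $r_\lambda$, the $B_{\lambda,\alpha}$ are diagonal, $C_\lambda$ is in Jordan form and commutes with them, and $B'=O(v^{1/h})$. Omitting $B'$ does not change the isomorphism class over $F((v^{1/h}))$.
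\end{lemma}
\begin{proof}
Split the connection according to the eigenvalues of $U$, as in \cite[Lemma 2.1]{Ch1}. In each block the leading coefficient is a scalar plus a nilpotent matrix. Make the latter strictly triangular and conjugate by $\mathrm{diag}(v^{i/r})$. Apart from $\lambda/v$, the block then has pole order less than $1$. Apply the Hukuhara--Levelt--Turrittin theorem \cite{Lev} to each block, and truncate the total gauge transformation at a high order.
\end{proof}

The normal form is unique in the following sense. The vanishing of the $B_{\lambda,\alpha}$, the eigenvalues of $C_\lambda$ modulo $\Q$, and the Jordan type of the nilpotent part $C_\lambda^{\mathrm{nil}}$ depend only on the connection, and are unaffected by extending $F$. A connection which becomes regular singular on a ramified cover is regular singular, and closures of nilpotent orbits are given by rank conditions. So the conclusion of Theorem \ref{main}, for the connection in \eqref{eq:HLT}, is equivalent to the following statement for each $\lambda$:
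\begin{equation}\label{eq:goal}
\text{all }B_{\lambda,\alpha}=0,\qquad \mathrm{spec}(C_\lambda)\subset\Q,\qquad \operatorname{rank}\,(C_\lambda^{\mathrm{nil}})^j\leq\rho_{\lambda,j}\quad(1\leq j\leq r).
\end{equation}

\textbf{Exponentiating the quantum connection}. Given $b$, choose integral ample classes $\omega_1,\dots,\omega_l$ forming a basis of $NS(X)_\Q$, such that $\omega$ is a positive combination of them. Write $Q^\beta=\prod_iQ_i^{\omega_i\cdot\beta}$, and regard
\[
z=(z_1,\dots,z_{l+r})=(Q_1,\dots,Q_l,\tau_1,\dots,\tau_r)
\]
as formal variables. Then $U(z):=E\star_\tau$ lies in $\Mat_r(\Q[[z]])$, and $U(0)=c_1\cup$ is nilpotent. Since $\K^\times$ is divisible, $b$ is obtained by substituting elements of absolute value less than $1$ for the $z_i$.

Assign to the $z_i$ rational weights $w_i$: those of the $Q_i$ are defined by $c_1=\sum_{i\leq l}w_i\omega_i$, and $\tau_j$ has weight $1-d_j$. Put $\theta=\sum_iw_iz_i\partial_{z_i}$ and $y\cdot z=(y^{w_i}z_i)_i$. The dimension axiom says that
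\begin{equation}\label{eq:homog}
U(y\cdot z)=y^{1-\mu}\,U(z)\,y^{\mu}.
\end{equation}
Set $q=e^t$, and let $\sigma=e^{t\theta}$ be the substitution $z\mapsto q\cdot z$. The operator $t\theta+U$ on $\Q[[z,t]]^r$ is nilpotent modulo each power of $(z,t)$. Its exponential is therefore defined, and is $\sigma$-semilinear by the Leibniz rule. Thus
\begin{equation}\label{eq:exp}
\exp(t\theta+U)=A^{QH}(z,q)\,\sigma,\qquad A^{QH}\in\GL_r(\Q[[z,q-1]]),\qquad A^{QH}(z,1)=\exp U(z).
\end{equation}
Moving $z$ by a multiple of $q-1$ only changes this operator by a gauge transformation:

\begin{lemma}\label{displace}
Let $\xi=(\xi_i)$ be new variables and put $z'_i=z_i(1+(q-1)\xi_i)$. There is $\Gamma\in\GL_r(\Q[\xi][[z,q-1]])$ such that $A^{QH}(z',q)=\Gamma^{-1}A^{QH}(z,q)\,\sigma(\Gamma)$.
\end{lemma}
\begin{proof}
Let $\mathcal D_i$ denote the operators $tQ_i\partial_{Q_i}+\omega_i\star_\tau$ and $t\tau_j\partial_{\tau_j}+\tau_j\phi_j\star_\tau$. They commute because the quantum connection is flat, and $\sum w_i\mathcal D_i=t\theta+U$. As in \eqref{eq:exp}, $\exp(\sum a_i\mathcal D_i)$ is the substitution $z_i\mapsto q^{a_i}z_i$ followed by a matrix $\Gamma\in\GL_r(\Q[a][[z,t]])$. It commutes with \eqref{eq:exp}, so $\Gamma\, A^{QH}((q^{a_i}z_i)_i,q)=A^{QH}(z,q)\,\sigma(\Gamma)$. Now substitute $a_i=\log(1+(q-1)\xi_i)/\log q$, which lies in $\Q[\xi][[q-1]]$.
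\end{proof}

\textbf{A splitting lemma}. We will also need an analytic version of the elementary splitting. Matrices over a valued field carry the maximum norm.

\begin{lemma}\label{split}
Let $\Omega$ be a complete non-archimedean field with an isometric automorphism $\sigma$ such that $|\sigma f-f|\leq\delta_0|f|$ for all $f$. Consider a matrix $A=a+Y+Y'$, where $a=\bigoplus_\lambda a_\lambda I$ with $|a_\lambda|=1$, $Y$ is block diagonal, and $Y'$ has zero diagonal blocks. Suppose that $|a_\lambda-a_{\lambda'}|\geq\delta>\max(\delta_0,\|Y\|,\|Y'\|)$ for $\lambda\neq\lambda'$. Then there is $V$ with $\|V\|<1$ such that $(1+V)^{-1}A\,\sigma(1+V)$ is block diagonal and differs from $a+Y$ by a matrix of norm at most $\|Y'\|$.
\end{lemma}
\begin{proof}
Use superscripts $d$ and $o$ for the block diagonal and off-diagonal parts. We solve $A(1+\sigma V)=(1+V)A''$ with $V=V^o$ and $A''$ block diagonal. The diagonal part says $A''=a+Y+(Y'\sigma V)^d$. The rest is
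\[
Va-aV=Y'+a(\sigma V-V)+Y\sigma V-VY+(Y'\sigma V)^o-V(Y'\sigma V)^d.
\]
The map $V\mapsto Va-aV$ has an inverse of norm at most $\delta^{-1}$ on off-diagonal matrices. Applying this inverse to the right hand side gives a contraction of the ball $\|V\|\leq\|Y'\|/\delta$.
\end{proof}

\section{Quantum $K$-theory}\label{sec:K}
In this section we recall the adelic characterization and deduce Proposition \ref{model}, the only statement from here that is used later.

Let $x$ be an auxiliary variable and put $\Lambda=\Q[[x,z]]$, with maximal ideal $\Lambda_+$. The Chern character identifies topological $K$-theory $K^0(X)\otimes\Q$ with $H$. The Adams operation $\Psi^m$ acts on $H^{2d}$ by $m^d$, and on $\Lambda$ by raising each variable to the $m$-th power. Cohomology classes are also viewed as operators, through the cup product. Laurent series in $t$ and rational functions of $q$ are understood coefficientwise in $(x,z)$. For a root of unity $\zeta$, we write $f_{(\zeta)}$ for the expansion of $f$ at $q=\zeta e^t$. An expansion is \emph{regular} if it has no negative powers of $t$.

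\textbf{The fundamental solution}. Let $\eta\in H\otimes\Lambda$ have constant term in $H^{\geq4}$. Define
\[
S_\eta(a)=a+\sum_{\beta,N,j}\frac{Q^\beta}{N!}\Big\langle\frac{\phi_j}{t-\psi},a,\eta,\dots,\eta\Big\rangle_{0,N+2,\beta}\phi^j,
\]
where $\{\phi^j\}$ is the Poincar\'e dual basis. Once $\beta$ and the number of insertions from $H^{\leq2}$ are fixed, the dimension axiom bounds both the number of insertions from $H^{\geq4}$ and the power of $\psi$. So the sum makes sense. We use the following standard facts. The operators $S_\eta^{\pm1}$ lie in $1+t^{-1}\Mat_r(\Q[t^{-1}][[x,z]])$, and $S_\eta(1)=1+\eta/t+O(t^{-2})$. The $\beta=0$ part of $S_\eta$ is $e^{\eta/t}$. Finally,
\begin{equation}\label{eq:intertwine}
(t\theta+c_1)\circ S_\eta=S_\eta\circ(t\theta+U_\eta),\qquad U_\eta:=(c_1+\theta\eta)\star_\eta.
\end{equation}
Note that $U_\tau=U$. The first two facts show that $\eta$ is determined by $S_\eta$ up to right multiplication by regular invertible matrices. We put
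\[
S_\eta^{[m]}:=\Psi^m\circ S_\eta(x^m,z^m,m^2t)\circ(\Psi^m)^{-1},
\]
where in this formula $\Psi^m$ acts on $H$ only.

\textbf{The adelic characterization}. For $\nu\in H\otimes\Lambda_+$, the permutation-equivariant $J$-function is
\begin{equation}\label{eq:J}
J(\nu)=1-q^{-1}+\nu+\sum_{\beta,N,j}Q^\beta\Big\langle\frac{\Phi_j}{1-q^{-1}\mathbb L},\nu,\dots,\nu\Big\rangle^{S_N}_{0,N+1,\beta}\Phi^j.
\end{equation}
Here $\{\Phi_j\}$ and $\{\Phi^j\}$ are dual bases for the Euler pairing, and $\mathbb L$ is the cotangent line at the first marked point. The bracket is the Euler characteristic of the $S_N$-invariant part of the cohomology of the virtual structure sheaf tensored with the insertions. Each coefficient of the sum is a rational function of $q$ with poles only at roots of unity. In the notation of \cite{Gi}, this is the case where all inputs $\mathbf t_k$ equal $\nu$. Our $q$ is the inverse of the one used there.

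Let $\mathcal L$ be the Lagrangian cone of the cohomological Gromov--Witten theory of $X$, with $t$ equal to minus the usual loop variable. Its tangent spaces are the images of the regular series under the operators $S_\eta$ \cite[Appendix 2]{CG1}.

\begin{thm}[Coates--Givental, Givental--Tonita, Givental]\label{adelic}\leavevmode
\begin{enumerate}[label=\arabic*)]
\item The $\beta=0$ part of $J(\nu)$ is $(1-q^{-1})\exp\big(\sum_{k\geq1}\Psi^k\nu/k(1-q^{-k})\big)$.
\item There are a class $\chi\in H^{\geq4}(X;\Q)$ and a series $\Delta\in e^{-\chi/t}\,H[[t]]^\times$, depending only on $X$, such that $J(\nu)_{(1)}\in\Delta\mathcal L$.
\item Let $\mathcal T$ be the tangent space of $\Delta\mathcal L$ at $J(\nu)_{(1)}$. If $\zeta\neq1$ has order $m$, then $J(\nu)_{(\zeta)}$ lies in the $\CC[[t,x,z]]$-span of $\Delta_\zeta\Psi^m(\mathcal T)$. Here $\Psi^m$ acts on $H\otimes\Lambda$ as above and sends $t$ to $m^2t$, and $\Delta_\zeta\in(H\otimes\CC[[t]])^\times$ depends only on $X$ and $\zeta$.
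\end{enumerate}
The same holds over $\Lambda[\varepsilon]/(\varepsilon^2)$, with $\Psi^k\varepsilon=\varepsilon^k$.
\end{thm}

Part 1) is the formula for a point \cite[Theorem 2]{Gi}, over the $\lambda$-ring $K^0(X)\otimes\Lambda$. Parts 2) and 3) are \cite[Theorem 1]{Gi}, together with the identification of the cone of fake quantum $K$-theory with $\Delta\mathcal L$. That identification is proved in \cite{CG2,Co} and stated in the section on fake quantum $K$-theory of \cite{GT}.

We add three comments on the translation. First, \cite{Gi} expands $J(q^{1/m}/\zeta)$ and lets $\Psi^m$ send $q$ to $q^m$; these two operations account for $m^2t$. Second, $\Delta_\zeta$ is given there as the exponential of a difference of two sums, whose polar parts cancel. Third, $\chi=\sum_{i\geq2}s_{i-1}\mathrm{ch}_i(T_X)$, where $\sum_is_iu^i/i!=\log\frac{u}{1-e^{-u}}$. Although $\chi$ is not small, this causes no convergence problem: one may rescale $u$ by a formal parameter, and by the dimension axiom every coefficient is polynomial in that parameter.

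Define $\eta=\eta(\nu)$ by requiring that $\mathcal T$ be spanned by the columns of $\Delta S_\eta$. At $x=z=0$ the space $\mathcal T$ consists of the regular series, so the constant term of $\eta$ is $\chi$. Define a matrix $T=T(\nu)$ by $J(\nu+\varepsilon a)=J(\nu)+\varepsilon\,T(a)$ for $a\in H$. Then $T\equiv1$ modulo $\Lambda_+$.

\begin{cor}\label{Tadelic}
For each root of unity $\zeta$, of order $m\geq1$, there is a series $D_\zeta\in e^{-\Psi^m\chi/m^2t}(H\otimes\CC[[t]])^\times$, independent of $\nu$ and with $D_1=\Delta$, such that $(D_\zeta S_\eta^{[m]})^{-1}T_{(\zeta)}$ is regular, with regular inverse.
\end{cor}
\begin{proof}
Put $D_\zeta=\Delta_\zeta\Psi^m(\Delta)$ for $\zeta\neq1$, and apply Theorem \ref{adelic} to $\nu+\varepsilon a$. For $\zeta=1$ it says that $T(a)_{(1)}\in\mathcal T$. For $m>1$ we have $\Psi^m\varepsilon=0$, so $\Psi^m(\mathcal T)$ does not depend on $\varepsilon$, and $T(a)_{(\zeta)}$ lies in the span of $\Delta_\zeta\Psi^m(\mathcal T)$. This proves regularity. At $x=z=0$ the matrix is a unit of $H\otimes\CC[[t]]$, which gives the rest.
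\end{proof}

\begin{lemma}\label{mirror}
One has $\eta(\nu)|_{z=0}=\chi+\sum_{k\geq1}k^{-2}\Psi^k(\nu|_{z=0})$. If $\delta\in H[[x]]$ and $\ba\neq0$ is a multi-index, then $\eta(\nu+\delta z^\ba)\equiv\eta(\nu)+\delta z^\ba$ modulo $(z)^{|\ba|+1}$.
\end{lemma}
\begin{proof}
By Theorem \ref{adelic}, the $\beta=0$ part of $T$ is $\exp\big(\sum_k\Psi^k\nu/k(1-q^{-k})\big)$. The polar part of the exponent at $q=1$ is $\sum_kk^{-2}\Psi^k\nu/t$. Comparison with $\Delta e^{\eta/t}$ gives the first claim. Modulo $(z)^{|\ba|+1}$, adding $\delta z^\ba$ to the input affects only the $\beta=0$ terms. Hence
\[
T(\nu+\delta z^\ba)\equiv\Big(1+\frac{\delta z^\ba}{1-q^{-1}}\Big)T(\nu),\qquad S_{\eta+\delta z^\ba}\equiv\Big(1+\frac{\delta z^\ba}{t}\Big)S_\eta.
\]
The ratio of the two prefactors is regular, and to this order it commutes with $T(\nu)$. The second claim follows from Corollary \ref{Tadelic} at $\zeta=1$.
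\end{proof}

\textbf{Integrality}. From now on $p$ is a large prime. In particular $p>n$, the weights $w_i$ lie in $\Z_{(p)}$, and the lattice $H_p=\bigoplus_j\Z_{(p)}\phi_j$ is a ring which contains $\chi$ and $c_1$, equals $\mathrm{ch}\,K^0(X)\otimes\Z_{(p)}$, and is self-dual for the Euler pairing. Fix a field isomorphism $\CC\cong\CC_p$. Put
\[
\OO=\Z_p[[q-1]],\qquad \OO'=\OO\big[(q^{p^j}-1)^{-1}:j\geq0\big].
\]
Elements of $\OO'$ are meromorphic functions on the disc $|q-1|<1$, so they have expansions at all $\zeta$ in the group $\boldsymbol\mu_{p^\infty}$ of $p$-power roots of unity. Weierstrass division gives $\OO'=\OO\oplus\OO_-$, where $\OO_-$ consists of the fractions $f/(q^{p^j}-1)^i$, with $f\in\Z_p[q]$, that vanish at $q=\infty$. In particular, an element of $\OO'$ which is regular at all $\zeta\in\boldsymbol\mu_{p^\infty}$ lies in $\OO$.

\begin{lemma}\label{integral}
If $\nu$ has coefficients in $H_p$, then $T(\nu)\in\GL_r(\OO'[[x,z]])$.
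\end{lemma}
\begin{proof}
Expand \eqref{eq:J} in powers of $q^{-1}$. Each coefficient is a polynomial over $\Q$ in finitely many coordinates of the input. If the input has coefficients in $K^0(X)$, its $N$-th external power is an integral $S_N$-equivariant class, graded by monomials, and the brackets are integers. By density of $\Z$ in $\Z_{(p)}$, they are $p$-integral whenever the input has coefficients in $H_p$. This also applies to $\nu+\varepsilon a$ with $a\in H_p$. Hence each coefficient of $T$ has the form $f/(q^N-1)^i$ with $f\in\Z_{(p)}[q^{\pm1}]$. In $\OO$, the element $q^N-1$ is a unit times some $q^{p^j}-1$. Invertibility follows from $T\equiv1$ modulo $(x,z)$.
\end{proof}

\textbf{Moving the center}. The matrix $T$ describes quantum cohomology near $\chi$. To reach the origin, we arrange that $\eta|_{z=0}=(1-x)\chi$, and then modify $T$ until it converges at $x=1$.

\begin{prop}\label{frame}
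Fix $M\geq1$. For all sufficiently large $p$ there are $\eta\in H[[z]]$ and $W\in\GL_r(\OO'[[z]])$ with the following properties.
\begin{enumerate}[label=\arabic*)]
\item $\eta\equiv\tau$ modulo $(z)^M$.
\item If $\zeta\in\boldsymbol\mu_{p^\infty}$ has order $m$, then $W_{(\zeta)}=u_\zeta S_\eta^{[m]}g_\zeta$, with $u_\zeta\in(H\otimes\CC_p[[t]])^\times$ and $g_\zeta\in\GL_r(\CC_p[[z,t]])$.
\item Modulo $(z,t)^M$, the matrices $g_1^{\pm1}$ have coefficients in $\Z_p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\TT=\CC_p\langle x\rangle$ be the ring of power series whose coefficients tend to zero. A subscript $\ba$ denotes the coefficient of $z^\ba$. Throughout, $\zeta$ lies in $\boldsymbol\mu_{p^\infty}$ and has order $m$.

\emph{Step 1: the part independent of $z$.} We only use inputs $\nu$ with coefficients in $H_p$ and with
\[
\nu|_{z=0}=-\sum_{k\geq1}\text{m\"ob}(k)\,x^k\,k^{-2}\Psi^k\chi,
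\]
where $\text{m\"ob}$ is the M\"obius function. This series is $p$-integral because $\chi\in H^{\geq4}$. By Lemma \ref{mirror} and M\"obius inversion, $\eta|_{z=0}=(1-x)\chi$. Likewise, $T_0:=T|_{z=0}$ is the exponential of a class whose polar part at $\zeta$ is $-x^m\Psi^m\chi/m^2t$.

We introduce a substitute for $T_0$, of Artin--Hasse type:
\[
\Theta=\exp\Big(-\sum_{j\geq0}x^{p^j}\,p^{-2j}\Psi^{p^j}\!\chi\ R_j(q)\Big),\qquad R_0=\frac1{1-q^{-1}},\quad R_j=\frac{p^j}{1-q^{-p^j}}-\frac{p^{j-1}}{1-q^{-p^{j-1}}}.
\]
The exponent is a nilpotent class and $p>n$, so $\Theta^{\pm1}\in H_p\otimes\OO'[[x]]$. The function $R_j$ has polar part $1/t$ at the roots of unity of order $p^j$, and no other poles. So the exponents of $\Theta$ and $T_0$ have the same polar part at each $\zeta$. Write $(1-e^{-t})^{-1}=t^{-1}+\sum_{i\geq0}b_it^i$ with $b_i\in\Q$. For $p^j>m$,
\begin{equation}\label{eq:Rj}
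(R_j)_{(\zeta)}=\sum_{i\geq0}b_i\big(p^{j(i+1)}-p^{(j-1)(i+1)}\big)t^i.
\end{equation}
Each coefficient tends to zero as $j\to\infty$. Therefore $\Theta_{(\zeta)}^{\pm1}\in H\otimes\TT((t))$, and
\[
u_\zeta(x):=\Theta_{(\zeta)}^{-1}D_\zeta\,S_\eta^{[m]}|_{z=0}\ \in\ (H\otimes\TT[[t]])^\times.
\]

\emph{Step 2: Birkhoff factorization.} By Lemma \ref{integral}, the matrix $\Theta^{-1}TT_0^{-1}\Theta$ has entries in $\OO'[[x,z]]$, and it equals $1$ at $z=0$. Using $\OO'=\OO\oplus\OO_-$ and induction on the degree in $z$, factor it uniquely as $WW_+$, with $W-1$ in $(z)\Mat_r(\OO_-[[x,z]])$ and $W_+-1$ in $(z)\Mat_r(\OO[[x,z]])$. Put
\[
V_\zeta=\Theta_{(\zeta)}^{-1}D_\zeta\,S_\eta^{[m]}\,u_\zeta(x)^{-1}.
\]
This matrix equals $1$ at $z=0$ and depends on $z$ only through $z^m$. By Corollary \ref{Tadelic} and Step 1, $V_\zeta^{-1}W_{(\zeta)}$ is regular. Thus, for $\ba\neq0$,
\begin{equation}\label{eq:rec}
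(W_\ba)_{(\zeta)}+\sum_{0\neq\bb\leq\ba}(V_\zeta^{-1})_\bb\,(W_{\ba-\bb})_{(\zeta)}\quad\text{is regular.}
\end{equation}
Since an element of $\OO_-$ is the sum of its polar parts, \eqref{eq:rec} determines $W_\ba$ recursively.

\emph{Step 3: the choice of $\nu$.} Let $\mathcal P$ be the $\CC_p$-span of the functions $(q-\zeta)^{-i}$, $i\geq1$. We choose the coefficients $\nu_\ba$ by induction on $|\ba|\geq1$, so that
\begin{equation}\label{eq:ind}
\eta_\ba\in H[x],\qquad W_\ba\in\Mat_r(\mathcal P\otimes_{\CC_p}\TT).
\end{equation}
Suppose this has been done in degrees below $|\ba|$, and start with $\nu_\ba=0$. Since $\eta|_{z=0}\in H^{\geq4}[x]$, each $(S_\eta)_\bb$ is a polynomial in $t^{-1}$, $x$, and the $\eta_{\bb'}$ with $0\neq\bb'\leq\bb$. If $m>|\ba|$, the sum in \eqref{eq:rec} vanishes. If $m>1$, it involves only lower coefficients of $\eta$ and $W$, so it has entries in $\TT((t))$. If $m=1$, the same is true apart from a single term $-\eta_\ba/t$. Hence
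\begin{equation}\label{eq:Wa}
W_\ba=\frac{\eta_\ba}{q-1}+Y_\ba,\qquad Y_\ba\in\Mat_r(\mathcal P\otimes\TT),
\end{equation}
where $Y_\ba$ is determined by the lower coefficients.

Let $\mathrm{Res}$ denote the coefficient of $q^{-1}$ at $q=\infty$. It maps $\OO_-$ to $\Z_p$. Applying it to \eqref{eq:Wa}, evaluated on $1\in H$, gives
\begin{equation}\label{eq:res}
\eta_\ba+\mathrm{Res}\,Y_\ba(1)\in H_p\otimes\Z_p[[x]].
\end{equation}
The second summand lies in $H\otimes\TT$. So all but finitely many $x$-coefficients of $\eta_\ba\in H[[x]]$ lie in $H_p$. By Lemma \ref{mirror}, we may now choose $\nu_\ba\in H_p[[x]]$ so as to cancel all $p$-integral $x$-coefficients of $\eta_\ba-\tau_\ba$. This does not affect $Y_\ba$, the lower coefficients of $W$, or the other $\eta_\bb$ with $|\bb|\leq|\ba|$. Then \eqref{eq:ind} holds. If $\mathrm{Res}\,Y_\ba(1)$ is $p$-integral, we even have $\eta_\ba=\tau_\ba$.

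\emph{Step 4: uniformity in $p$.} Consider families of elements of $\TT((t))$, one for each large $p$. Call a family \emph{tame} if its pole order is bounded for large $p$ and, for each $i$, its coefficient of $t^i$ lies in $\Z_p\langle x\rangle$ for all large $p$. Tame families form a ring containing $\Q[x]((t))$, and this ring is closed under taking polar parts in $q-1$. The families $\Delta^{\pm1}$ are tame, and so are $\Theta_{(1)}^{\pm1}$ by \eqref{eq:Rj}. Hence so are $u_1(x)^{\pm1}$.

We claim that for each fixed $\ba\neq0$, one has $\eta_\ba=\tau_\ba$ for large $p$, and $(W_\ba)_{(1)}$ is tame. Assume this in lower degrees. For $p>|\ba|$, only $\zeta=1$ contributes to $Y_\ba$, which is then the polar part of a tame family. So $\mathrm{Res}\,Y_\ba(1)$ is $p$-integral for large $p$. The claim follows from Step 3 and \eqref{eq:Wa}.

\emph{Step 5: setting $x=1$.} By \eqref{eq:ind}, each entry of $W_\ba$ can be written as $f/(q^{p^j}-1)^i$ with $f\in\TT[q]$. Its $x$-coefficients lie in $\OO_-$, so $f\in\Z_p\langle x\rangle[q]$. We may therefore set $x=1$, and obtain $\eta\in(z)H[[z]]$ and $W\in\GL_r(\OO'[[z]])$. The class $u_\zeta(x)$ becomes a unit $u_\zeta$, and $V_\zeta$ becomes $u_\zeta S_\eta^{[m]}u_\zeta^{-1}$. All terms of \eqref{eq:rec} have entries in $\TT((t))$, so $V_\zeta^{-1}W_{(\zeta)}$ remains regular; it equals $1$ at $z=0$. This proves 2), with $g_\zeta=u_\zeta^{-1}V_\zeta^{-1}W_{(\zeta)}$. Properties 1) and 3) follow from Step 4.
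\end{proof}

Since $q^{w_i}\in\OO$, the substitution $\sigma$ acts on $\OO'[[z]]$. At a $p$-th root of unity $q=\zeta$ it satisfies $\sigma^p=1$.

\begin{prop}\label{model}
Fix $M\geq1$. For all sufficiently large $p$ there are $A\in\GL_r(\Z_p[[z,q-1]])$ and $U'\in\Mat_r(\Q[[z]])$ with the following properties.
\begin{enumerate}[label=\arabic*)]
\item $A\equiv A^{QH}$ modulo $(z,q-1)^M$, and $U'\equiv U$ modulo $(z)^M$.
\item For a primitive $p$-th root of unity $\zeta$, the $q$-curvature
\[
\mathcal F(z):=(A\sigma)^p|_{q=\zeta}\in\GL_r(\Z_p[\zeta][[z]])
\]
is conjugate under $\GL_r(\CC_p[[z]])$ to $\exp U'(z^p)$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\eta$ and $W$ from Proposition \ref{frame}. Put $U'=U_\eta$, which is congruent to $U$ modulo $(z)^M$, and
\[
A=W^{-1}e^{c_1}\sigma(W)\in\GL_r(\OO'[[z]]).
\]
As in \eqref{eq:exp}, write $\exp\big((t\theta+U')/m\big)=A_m(z,t)\,e^{t\theta/m}$. Then $A_m\in\GL_r(\Q[[z,t]])$ and $A_m(z,0)=\exp(U'/m)$. Exponentiating \eqref{eq:intertwine} gives $A_m=S_\eta^{-1}e^{c_1/m}\,e^{t\theta/m}(S_\eta)$.

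Let $\zeta\in\boldsymbol\mu_{p^\infty}$ have order $m$. At $q=\zeta e^t$, the substitution $\sigma$ multiplies $z_i^m$ by $e^{w_it'/m}$, where $t'=m^2t$. Moreover, $e^{c_1}\Psi^m=\Psi^me^{c_1/m}$ on $H$, and $u_\zeta$ commutes with $e^{c_1}\sigma$. Therefore
\begin{equation}\label{eq:Azeta}
A_{(\zeta)}=g_\zeta^{-1}\,\Psi^mA_m(z^m,m^2t)(\Psi^m)^{-1}\,\sigma(g_\zeta).
\end{equation}
Thus $A^{\pm1}$ are regular at every $\zeta$, and $A\in\GL_r(\OO[[z]])$.

Take $m=p$ and $t=0$ in \eqref{eq:Azeta}. The middle factor is then $\Psi^p\exp(U'(z^p)/p)(\Psi^p)^{-1}$, which is fixed by $\sigma$. The product $A\,\sigma(A)\cdots\sigma^{p-1}(A)$ telescopes, and this proves 2).

Finally take $m=1$. We have $A_1\equiv A^{QH}$ modulo $(z,t)^M$. For $p>M$, part 3) of Proposition \ref{frame} lets us choose $g\in\GL_r(\Z_p[[z,q-1]])$ congruent to $g_1$ modulo $(z,q-1)^M$. Replacing $A$ by $gA\,\sigma(g)^{-1}$ achieves 1) and preserves 2).
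\end{proof}

For example, if $X$ is a point then $A^{QH}=\exp\big(z(q-1)/\log q\big)$, which is not $p$-integral. The matrix $A$ can be taken to be gauge equivalent to the Artin--Hasse exponential of $qz$.

\section{Proof of Theorem \ref{main}}\label{sec:proof}
By Lemmas \ref{odd} and \ref{arcs}, Theorem \ref{main} is a consequence of the following statement.

\begin{prop}\label{arc}
Let $L$ be a number field and let $\gamma=(\gamma_i)$ with $\gamma_i\in sL[[s]]$. Then the connection $v\partial_v+\mu-U(\gamma)/v$, with coefficient field $L((s))$, satisfies \eqref{eq:goal}.
\end{prop}

Enlarging $L$ and replacing $s$ by a root, we may assume that \eqref{eq:HLT} holds over $F=L((s))$. We also assume that $h$ is even and that all $hw_i$ are integers. Since $U(0)$ is nilpotent, each $\lambda$ lies in $sL[[s]]$. Write $\ord$ for the order in $s$, and put $\mathcal Y=L[y^{\pm1/h}]$. We will choose integers $N$, $k$, $M$ and $p$, in this order.

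\textbf{The formal $q$-difference operator}. Choose $N\geq1$ such that
\begin{equation}\label{eq:N}
N>\ord(\lambda-\lambda')\quad\text{for }\lambda\neq\lambda',\qquad N>r\cdot\ord(c-c(0)),
\end{equation}
where $c$ runs over the nonconstant eigenvalues of the $C_\lambda$ that lie in $L[[s]]$.

Let $k\geq N$ be a multiple of $h$. Substitute $q=1+s^k$ and $t=\log q$, and let $\sigma=q^{y\partial_y}$ act on $\mathcal Y((s))$. The entries of $G^{\pm1}$ and $B'$ are rational functions of $v^{1/h}$ over $L((s))$. So for large $k$,
\[
G(t/y)\in\GL_r(\mathcal Y((s))),\qquad B'(t/y)=O(s^N),\qquad tB_\lambda(t/y)=O(s^N).
\]
Fix such a $k$, large enough that each nonzero entry of each $B_{\lambda,\alpha}$ has order less than $\alpha k$. Put
\[
\kappa_\lambda=\min\big(k,\ \ord\,tB_\lambda(t/y)\big)\geq N.
\]
Different terms of $B_\lambda(t/y)$ carry different powers of $y$, and the off-diagonal entries of $C_\lambda$ are $0$ or $1$. This gives a dichotomy.
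\begin{enumerate}[label=(\Alph*)]
\item If $\kappa_\lambda<k$, the coefficient of $s^{\kappa_\lambda}$ in $tB_\lambda(t/y)$ is a nonzero diagonal matrix.
\item If $\kappa_\lambda=k$, then all $B_{\lambda,\alpha}$ vanish and $C_\lambda$ has entries in $L[[s]]$.
\end{enumerate}

\begin{lemma}\label{formalgauge}
Put $Z_i=y^{w_i}\gamma_i(s)(1+s^k\xi_i)$. There is $G_1\in\GL_r(\mathcal Y[\xi]((s)))$ such that
\begin{equation}\label{eq:formalgauge}
G_1^{-1}A^{QH}(Z,q)\,\sigma(G_1)=\bigoplus_\lambda a_\lambda\big(1+tB_\lambda(t/y)+O(s^{\kappa_\lambda+N})\big)+O(s^{k+N}),
\end{equation}
where $a_\lambda=\exp\big(y\lambda(q-1)/t\big)$. The right hand side does not involve $\xi$.
\end{lemma}
\begin{proof}
By Lemma \ref{displace}, we may set $\xi=0$. Then $A^{QH}(Z,q)\sigma$ is the exponential of $ty\partial_y+U(y\cdot\gamma)$. By \eqref{eq:homog}, the gauge transformation $y^{-\mu}$ turns the latter operator into $ty\partial_y-t\mu+yU(\gamma)$. With $v=t/y$, this is $-t\,(v\partial_v+\mu-U(\gamma)/v)$. By \eqref{eq:HLT}, the further gauge transformation $G(t/y)$ turns it into
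\[
ty\partial_y+\bigoplus_\lambda\big(y\lambda+tB_\lambda(t/y)\big)+O(s^{k+N}).
\]
The error remains $O(s^{k+N})$ after exponentiating. For a parameter $a$ one has
\[
\exp\big(a(ty\partial_y+y\lambda+tB_\lambda)\big)=\exp\big(y\lambda(e^{at}-1)/t\big)\exp\big(a(ty\partial_y+tB_\lambda)\big),
\]
since both sides solve the same differential equation in $a$. Take $a=1$. The operator $ty\partial_y+tB_\lambda$ raises the order by at least $\kappa_\lambda$. Evaluating on constant vectors shows that its exponential is $\big(1+tB_\lambda+O(s^{2\kappa_\lambda})\big)\sigma$.
\end{proof}

\textbf{The $p$-adic specialization}. Choose $M$ large compared with $N$, $k$, the pole orders of $G_1^{\pm1}$, and the orders of the nonzero $\gamma_i$. In particular, we require $M>r^3N+r^2k$. For a series $f$ in $s$, let $\bar f$ be the sum of its terms of order less than $M$. Only finitely many series are involved, and their truncations are Laurent polynomials independent of $p$. Take $p$ so large that it is unramified in $L$ and prime to $h$, that Proposition \ref{model} applies, and that all nonzero coefficients of these truncations are units at the primes above $p$. We include the differences $\lambda-\lambda'$ among the series.

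Fix any embedding $L\subset\CC_p$. Let $\mathfrak o$ be the ring of integers in the closure of $L$, with Frobenius automorphism $\varphi$. For $f\in\mathfrak o[y^{\pm1/h},s]$, let $f^\varphi$ be the result of applying $\varphi$ to the coefficients, and put $\Fr(f)=f^\varphi(y^p,s^p)$. Then $\Fr(f)\equiv f^p$ modulo $p$.

Let $\zeta$ be a primitive $p$-th root of unity and put $\pi=\zeta-1$. Choose $\varpi\in\CC_p$ with $\varpi^k=\pi$, so that $|p|=|\varpi|^{k(p-1)}$. We evaluate all truncations at $s=\varpi$, which corresponds to $q=\zeta$. The values lie in the completion $\Omega$ of $\CC_p(y^{1/h})$ for the Gauss norm. On $\Omega$, the automorphism $\sigma(y^{1/h})=\zeta^{1/h}y^{1/h}$ has order $p$ and satisfies $|\sigma f-f|\leq|\pi||f|$. From now on, $O(a)$ denotes a matrix or a $\CC_p$-linear operator of norm at most $|a|$.

The variables $\xi_i$ serve to place the $p$-th power of our point exactly on the Frobenius twist of the arc. If $\gamma_i\neq0$, then $\Fr(\bar\gamma_i)/\bar\gamma_i^{\,p}=1+O(p)$. Choose a $p$-th root of this number and write it as $1+\pi\xi_i$. Then $|\pi\xi_i|\leq|p|^{1/p}$, so $|\xi_i|\leq|\varpi|^{-k/p}$. If $\gamma_i=0$, put $\xi_i=0$. From now on, $Z$ denotes the resulting point over $\Omega$:
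\begin{equation}\label{eq:Zp}
Z_i=y^{w_i}\bar\gamma_i(\varpi)(1+\pi\xi_i),\qquad Z_i^p=\Fr(y^{w_i}\bar\gamma_i).
\end{equation}
For large $p$, each of the finitely many monomials in $\xi$ occurring in our truncations has absolute value at most $|\varpi|^{-1}$.

Consider $\mathcal A=A(Z,\zeta)\sigma$, with $A$ from Proposition \ref{model}. Since $A$ is integral, replacing it by the Taylor polynomial of $A^{QH}$ of degree less than $M$ changes $A(Z,\zeta)$ by $O(\varpi^M)$. Now truncate \eqref{eq:formalgauge} and the identity $G_1G_1^{-1}=1$, and evaluate. The errors are $O(\varpi^{M-\ell})$, and $\bar G_1^{\pm1}=O(\varpi^{-\ell})$, for an integer $\ell$ depending only on the pole orders of $G_1^{\pm1}$. By the choice of $M$ we may assume $M-\ell\geq k+N$. So \eqref{eq:formalgauge} holds for $A(Z,\zeta)$, with $\varpi$ in place of $s$. By \eqref{eq:N} we have $|\bar a_\lambda-\bar a_{\lambda'}|>|\varpi|^N$ for $\lambda\neq\lambda'$, so Lemma \ref{split} applies. We obtain $G_2\in\GL_r(\Omega)$ with $G_2^{\pm1}=O(\varpi^{-\ell})$ and
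\begin{equation}\label{eq:blocks}
G_2^{-1}\mathcal AG_2=\bigoplus_\lambda\bar a_\lambda(1+Y_\lambda)\sigma,\qquad Y_\lambda=\overline{tB_\lambda(t/y)}+O(\varpi^{\kappa_\lambda+N}).
\end{equation}
Taking $p$-th powers, and writing $\Nm f=\prod_{i=0}^{p-1}\sigma^if$, gives
\begin{equation}\label{eq:curv}
G_2^{-1}\mathcal F(Z)G_2=\bigoplus_\lambda\mathcal F_\lambda,\qquad \mathcal F_\lambda=\Nm(\bar a_\lambda)(1+\Xi_\lambda),\qquad\Xi_\lambda=\big((1+Y_\lambda)\sigma\big)^p-1.
\end{equation}
The operator $(1+Y_\lambda)\sigma-1$ is $O(\varpi^{\kappa_\lambda})$. Since $\kappa_\lambda\leq k$, the binomial theorem shows that the matrix $\Xi_\lambda$ is $O(\varpi^{p\kappa_\lambda})$.

\begin{lemma}\label{norm}
Let $\epsilon_\lambda$ be the truncation of $e^{y\lambda}$. Then $\Nm(\bar a_\lambda)=\Fr(\epsilon_\lambda)+O(\varpi^{pk+N})$. For $\lambda\neq\lambda'$, one has $|\Fr(\epsilon_\lambda)-\Fr(\epsilon_{\lambda'})|>|\varpi|^{pN}$.
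\end{lemma}
\begin{proof}
Keep $s$ as a variable. The product $P=\prod_i\bar a_\lambda(\zeta^iy,s)$ is symmetric in the $\zeta^i$, so it lies in $\mathfrak o[y,s]$. It is congruent to $\bar a_\lambda^{\,p}$ modulo $\pi$. Since $\mathfrak o$ is unramified, $P\equiv\Fr(\bar a_\lambda)$ modulo $p$. Next, $\log a_\lambda$ is linear in $y$ and $\sum_i\zeta^i=0$, so $P\equiv1$ modulo $s^M$. Also $\Fr(\bar a_\lambda)\equiv1$ modulo $s^p$. Hence $P-\Fr(\bar a_\lambda)$ is divisible by $ps^M$. Finally, $a_\lambda\equiv e^{y\lambda}$ modulo $s^{k+1}$, so $\Fr(\bar a_\lambda)\equiv\Fr(\epsilon_\lambda)$ modulo $s^{p(k+1)}$. At $s=\varpi$, both errors are $O(\varpi^{pk+N})$. The last claim holds because $\Fr(\epsilon_\lambda-\epsilon_{\lambda'})$ has order $p\cdot\ord(\lambda-\lambda')$, with a unit as leading coefficient.
\end{proof}

We can now compare \eqref{eq:curv} with the other description of the $q$-curvature.

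\begin{lemma}\label{minors}
For each $\lambda$ and $1\leq j\leq r$, all minors of size $\rho_{\lambda,j}+1$ of $(\varpi^{-p\kappa_\lambda}\Xi_\lambda)^j$ are $O(\varpi^N)$.
\end{lemma}
\begin{proof}
Put $\rho=\rho_{\lambda,j}<r$ and $f(\mathsf T)=(\mathsf T-\epsilon_\lambda)^j\prod_{\lambda'\neq\lambda}(\mathsf T-\epsilon_{\lambda'})^r$. By \eqref{eq:homog}, $\exp U(y\cdot\gamma)$ is conjugate to $\exp(yU(\gamma))$. Before truncation, applying $f$ to it therefore gives a matrix of rank $\rho$. Since $U'\equiv U$ modulo $(z)^M$ and $U'$ has rational coefficients, we get
\begin{equation}\label{eq:wedge}
\textstyle\bigwedge^{\rho+1}f^\varphi\big(\exp U'(y\cdot\bar\gamma^\varphi)\big)\equiv0\pmod{s^M}.
\end{equation}
The conjugation in Proposition \ref{model} need not converge at $Z$, so we use it in the ring
\[
\mathcal B=\OO_{\CC_p}[y^{\pm1/h},s,z]\big/\big(s^M,\ z_i^p-y^{w_i}\bar\gamma_i^\varphi(s)\big),
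\]
where $\OO_{\CC_p}$ is the valuation ring of $\CC_p$. This ring is free over $\OO_{\CC_p}$, and the $z_i$ are nilpotent in it. The matrix $\bigwedge^{\rho+1}f^\varphi(\mathcal F(z))$ is defined over $\mathcal B$. It vanishes over $\mathcal B[1/p]$, by Proposition \ref{model} and \eqref{eq:wedge}. Hence it vanishes over $\mathcal B$. By \eqref{eq:Zp}, the assignments $y^{1/h}\mapsto y^{p/h}$, $s\mapsto\varpi^p$, $z\mapsto Z$ define a homomorphism from $\mathcal B$ to the valuation ring of $\Omega$ modulo $\varpi^{pM}$. Thus $\bigwedge^{\rho+1}\Fr(f)(\mathcal F(Z))=O(\varpi^{pM})$. Conjugating by $G_2$ and restricting to one block gives
\[
\textstyle\bigwedge^{\rho+1}\Fr(f)(\mathcal F_\lambda)=O(\varpi^{pM-2r\ell}).
\]
We have $\Xi_\lambda=O(\varpi^{pN})$. By Lemma \ref{norm}, each factor $\mathcal F_\lambda-\Fr(\epsilon_{\lambda'})$ with $\lambda'\neq\lambda$ is therefore invertible, with inverse $O(\varpi^{-pN})$. By the same lemma,
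\[
\mathcal F_\lambda-\Fr(\epsilon_\lambda)=\Nm(\bar a_\lambda)\,\varpi^{p\kappa_\lambda}\big(\varpi^{-p\kappa_\lambda}\Xi_\lambda+O(\varpi^N)\big).
\]
Dividing by the invertible factors and the scalars leaves
\[
\textstyle\bigwedge^{\rho+1}\Big(\big(\varpi^{-p\kappa_\lambda}\Xi_\lambda+O(\varpi^N)\big)^j\Big)=O\big(\varpi^{p(M-r^3N-r^2k)-2r\ell}\big).
\]
For large $p$ the right hand side is $O(\varpi^N)$. Since $\varpi^{-p\kappa_\lambda}\Xi_\lambda=O(1)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{arc}]
Fix $\lambda$ and omit it from the notation. Since $\rho_{\lambda,r}=0$, Lemma \ref{minors} gives
\begin{equation}\label{eq:nilp}
(\varpi^{-p\kappa}\Xi)^r=O(\varpi^N).
\end{equation}

\emph{Exponential type.} Suppose we are in case (A), and let $Y_0$ be the nonzero diagonal matrix appearing there. It has norm $1$. Since $\sigma-1=O(\varpi^k)$ and $\kappa<k$, we have $(1+Y)\sigma=1+\varpi^\kappa(Y_0+O(\varpi))$. In the $p$-th power, the intermediate binomial terms are $O(p\varpi^\kappa)$, hence $O(\varpi^{p\kappa+1})$. So $\varpi^{-p\kappa}\Xi=Y_0^p+O(\varpi)$, which contradicts \eqref{eq:nilp}. We are therefore in case (B), and all $B_{\lambda,\alpha}$ vanish.

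\emph{Rationality.} Now $Y=\pi\bar C+O(\pi\varpi^N)$. If two operators $P,P'$ are $O(\pi)$, then
\[
\|(1+P)^p-(1+P')^p\|\leq|p|\,\|P-P'\|,
\]
by the binomial theorem and $|\pi|^{p-1}=|p|$. The matrix $\bar C$ does not involve $y$, so it commutes with $\sigma$. It follows that
\[
\Xi=(1+\pi\bar C)^p-1+O(p\pi\varpi^N)=\pi^p\bar C^p+p\pi\bar C+O(p\pi\varpi^N).
\]
From $(1+\pi)^p=1$ we get $p\pi=-\pi^p+O(p\pi^2)$. Hence
\begin{equation}\label{eq:AS}
\varpi^{-pk}\,\Xi=\bar C^p-\bar C+O(\varpi^N).
\end{equation}
Let $c$ be a diagonal entry of the triangular matrix $C$, and put $c_0=c(0)$. By \eqref{eq:nilp} and \eqref{eq:AS},
\begin{equation}\label{eq:c}
|\bar c^{\,p}-\bar c|^r\leq|\varpi|^N.
\end{equation}
In particular $|c_0^p-c_0|<1$, so $c_0^p-c_0\in p\mathfrak o$. Suppose $c$ is not constant, and let $i=\ord(c-c_0)$. Since $\bar c^{\,p}=c_0^p+O(p)+O(\varpi^p)$, for large $p$ we have $|\bar c^{\,p}-\bar c|=|\varpi|^i$. This contradicts \eqref{eq:c} and \eqref{eq:N}. Thus $c\in L$. The embedding $L\subset\CC_p$ was arbitrary, so $c^p\equiv c$ modulo every prime of $L$ above every large $p$. By the Chebotarev density theorem, $c\in\Q$.

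\emph{The nilpotent part.} The matrix $C$ is now in Jordan form with rational eigenvalues, so $C^p-C\equiv-C^{\mathrm{nil}}$ modulo $p$ for large $p$. By \eqref{eq:AS} and Lemma \ref{minors}, the minors of size $\rho_{\lambda,j}+1$ of $(C^{\mathrm{nil}})^j$ are divisible by $p$. They are integers independent of $p$, so they vanish. This completes the proof of \eqref{eq:goal}.
\end{proof}

\appendix
\section{Two reductions}\label{app}
\begin{lemma}\label{odd}
If Theorem \ref{main} holds on the even cohomology of all smooth projective varieties, then it holds on their full cohomology.
\end{lemma}
\begin{proof}
Let $\Sigma$ be an elliptic curve. Extend $b$ to a point for $X\times\Sigma$ by pulling back $\tau$, and by weighting a curve of degree $d$ over $\Sigma$ with an extra factor $a^d$, where $0<|a|<1$. Every genus zero stable map to $X\times\Sigma$ is constant in the second factor. So the quantum product on $H^*(X)\otimes H^*(\Sigma)$ is the tensor product of $\star_\tau$ and the cup product, and the Euler field acts by $(E\star_\tau)\otimes1$. The connection on $H^{\mathrm{ev}}(X\times\Sigma)$ is therefore the sum of two copies of the odd part of $\nabla^b$ and two copies of its even part, the latter with $\mu$ shifted by $\pm\frac12$. The first two conditions in \eqref{eq:goal} pass to direct summands and are unaffected by these shifts. In the third condition, both sides for $X\times\Sigma$ are twice the corresponding ranks for $H^*(X)$.
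\end{proof}

\begin{lemma}\label{arcs}
Proposition \ref{arc} implies Theorem \ref{main} on even cohomology.
\end{lemma}
\begin{proof}
The point $b$ defines a homomorphism $\Q[[z]]\to\K$. Its image $R$ is a complete Noetherian local domain with residue field $\Q$. Let $R_0\subset R$ be the $\Q$-algebra generated by the entries of $U(b)$; it is countable. We will find a number field $L$ and a local homomorphism $R\to L[[s]]$ which is injective on $R_0$. Such a homomorphism is continuous, so it is given by a substitution $z=\gamma(s)$ as in Proposition \ref{arc}. The connections at $b$ and at $\gamma$ then both arise by extension of scalars from one connection with coefficient field $\mathrm{Frac}(R_0)$. Since \eqref{eq:goal} is insensitive to field extensions, this suffices.

By Cohen's structure theorem, $R$ is finite over a subring $\Q[[u_1,\dots,u_d]]$. For each nonzero $f\in R_0$, choose a nonzero $f'\in fR\cap\Q[[u]]$. Consider the set of $u(s)$ in the complete metric space $(s\Q[[s]])^d$ for which $f'(u(s))=0$. It is closed, and it has empty interior: if $f'$ vanished on a ball around $u(s)$, then $f'(u(s)+u)$ would vanish in $\Q[[s,u]]$, and setting $s=0$ would give $f'=0$. By Baire's theorem, there is one $u(s)$ at which none of the countably many $f'$ vanishes.

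Since $R$ is integral over $\Q[[u]]$, the substitution $u=u(s)$ extends to a homomorphism from $R$ to an algebraic closure of $\Q((s))$. It is injective on $R_0$ by construction. Its image is contained in a ring generated over $\Q[[s]]$ by finitely many integral elements, and hence in $L[[s^{1/h}]]$ for some number field $L$ and some $h$. It is local, because a power of the maximal ideal of $R$ lies in $(u)R$. Renaming $s^{1/h}$ as $s$ finishes the proof.
\end{proof}

\end{document}
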